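# The Thermodynamic Bethe Equations for Rational Spin Chains of any Lie Type and any Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free energy of the integrable nearest-neighbor chain whose sites carry an arbitrary Kirillov–Reshetikhin module of the Yangian of an arbitrary simple Lie algebra $\mathfrak g$. This includes all $\mathfrak{gl}(n)$ chains with rectangular Young diagrams. We prove that the thermodynamic Bethe equations hold at every temperature and for both signs of the coupling. No hypothesis on Bethe roots or on zeros of transfer matrices is made. For the antiferromagnetic chains of integer level $\ell$ we deduce the ground state energy, the residual entropies of impurities, and the low-temperature law with the Wess–Zumino–Witten central charge $\ell\dim\mathfrak g/(\ell+h^\vee)$.

## 1 Introduction, Overview and Outlook

Frassek, Łukowski, Meneghelli and Staudacher [1] found closed expressions for the Hamiltonians of the integrable $\mathfrak{gl}(n)$ chains with a rectangular Young diagram at each site, and derived their Bethe equations from Q-operators. For a long chain, the main quantity one wants from such equations is the free energy. The accepted answer is the *thermodynamic Bethe ansatz* (TBA). It was introduced for the Bose gas [2], and extended to the Heisenberg chain [3], to higher spin [4], to $\mathfrak{gl}(n)$ [5] and to all simple Lie algebras [6]. See [7] for a review.

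The usual derivation assumes that Bethe roots form strings, which is false if taken literally [8]. A second derivation [9] starts from the fusion relations of transfer matrices. It assumes instead, on numerical evidence, that certain eigenvalues have no zeros in a strip.

Here we prove the TBA for every simple Lie algebra $\mathfrak g$ and every Kirillov–Reshetikhin (KR) module. For the antiferromagnetic chains of integer level $\ell$ we then prove that the free energy per site at temperature $T\to0$ is
$$f=e_0-\frac{\pi c}{6v}\,T^2+o(T^2),\qquad c=\frac{\ell\dim\mathfrak g}{\ell+h^\vee},\qquad v=\frac{2\pi}{h^\vee},\tag{1.1}$$
with an explicit $e_0$. Here $h^\vee$ is the dual Coxeter number. This is the law on which the identification of these chains with Wess–Zumino–Witten models rests [10]. For $\mathfrak{gl}(n)$ the level is the number of columns of the Young diagram, so all rectangular diagrams are covered.

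In Section 2 we compute the free energy without diagonalizing anything. Section 2.1 collects the representation theory. In Section 2.2 we insert an impurity carrying a Yangian module $W$, and define $T[W]$ as the factor by which it changes the partition function of the infinite chain. Section 2.3 shows that these numbers obey the fusion relations. The key step is in Section 2.4. For a KR module $W$, the product $W(u)\otimes W(\bar u)$ is *unitary* throughout the strip in which zeros must be excluded, as we prove in Appendix A. Thus $|T[W(u)]|^2$ is a ratio of partition functions of two Hermitian Hamiltonians with bounded difference, and cannot vanish. A maximum principle in Section 2.5 shows that these properties determine the T-functions. Section 2.6 converts the result into the TBA equations.

Section 3 treats low temperatures. We find the ground state energy in a field in Section 3.1. In Section 3.2 we subtract the zero-field ground state, using kernels studied in Appendix B. Section 3.3 gives the impurity entropies, Section 3.4 proves (1.1), and Section 3.5 spells out the case of $\mathfrak{gl}(n)$.

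The closest rigorous results in the literature concern the Bose gas [11] and the spin-$\frac12$ XXZ chain. For the latter, see [12] for the ground state and [13] for the quantum transfer matrix at high and at low temperature. Unique solvability of certain finite TBA systems was shown in [14]. We know of no proof of the TBA for a chain of the present family with higher rank or higher spin. Several of our tools have a history. Integrable impurities in spin chains go back to [15], and fusion relations for impurity partition functions appear in field theory in [16]. The dilogarithm computation of Section 3.4 is the standard one [6, 7], to which we add the estimates.

Some questions remain open. We do not treat non-compact or supersymmetric chains. For non-simply-laced $\mathfrak g$ the level can be fractional, and then we obtain the TBA equations but no analog of (1.1). We also make no statement about individual Bethe roots or about the spectrum of a finite ring.

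## 2 T-functions

### 2.1 Review and Setting

Normalize the invariant form of $\mathfrak g$ by $(\alpha,\alpha)=2$ for long roots, and let $\Omega$ be the Casimir tensor. Let $\alpha_a$ and $\omega_a$ be the simple roots and fundamental weights. Put $d_a=(\alpha_a,\alpha_a)/2$ and $\rho=\sum_a\omega_a$, and write $a\sim b$ for adjacent nodes. The letter $C$ denotes positive constants.

The Yangian [17], with deformation parameter $\hbar=i$, is generated by $x$ and $J(x)$ for $x\in\mathfrak g$. Its coproduct is
$$\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac i2[x\otimes1,\Omega].\tag{2.1}$$
All modules are finite-dimensional. The module $W(u)$ arises from $W$ by $J(x)\to J(x)+ux$. A module is *unitary* if it has a positive definite inner product for which $x$ and $J(x)$ are anti-Hermitian whenever $x$ lies in the compact real form $\mathfrak k$.

The *string* of type $(a,m)$ with center $u$ consists of the points
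$$u_j=u+\tfrac i2d_a(m+1-2j),\qquad j=1,\dots,m.$$
The KR module $W_{a,m}(u)$ is the irreducible module whose $a$-th Drinfeld polynomial $P_a$ has these zeros, the other polynomials being $1$. In our convention the Cartan currents act on the top vector by $P_a(z+id_a/2)/P_a(z-id_a/2)$. The highest weight is $m\omega_a$, and $W_{a,0}$ is trivial. For $\mathfrak{sl}(n)$ this is the rectangle with $a$ rows and $m$ columns.

Let $M_{a,m}(u)$ be the tensor product, over $b\sim a$, of the following KR modules.

- If $d_b\le d_a$, take $W_{b,\,md_a/d_b}(u)$.
- If $d_b>d_a$, split the points $u_j$ into $d_b/d_a$ interlaced strings of step $id_b$, possibly empty, and take their KR modules at node $b$.

In the second case the strings form a collection symmetric about $u$, and their centers are at distance less than $d_b/2$ from $u$. The highest weight of $M_{a,m}$ is $2m\omega_a-m\alpha_a$.

Fix the site module $V=W_{r,s}(0)$. For irreducible $W$ let
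$$\check R_W(z):V(z)\otimes W\to W\otimes V(z)$$
be the rational intertwiner that fixes the product of the top vectors. Up to a scalar and the flip, it is the image of the universal R-matrix. It tends to the flip as $z\to\infty$, and is regular and invertible wherever $V(z)\otimes W$ is irreducible. For a tensor product of irreducible modules, $\check R_W$ denotes the composition of these intertwiners. We use four facts.

**(K1)** The module $W_{a,m}(u)\otimes W_{b,l}(0)$ is irreducible if $2|\mathrm{Im}\,u|<|d_am-d_bl|+d_a+d_b$.

**(K2)** The module $W=W_{a,m}(u+\frac i2d_a)\otimes W_{a,m}(u-\frac i2d_a)$ has two composition factors. They are $W_{a,m+1}(u)\otimes W_{a,m-1}(u)$ and $M_{a,m}(u)$.

**(K3)** On the first factor, $\check R_W(z)$ induces the intertwiner of that factor. On the second it induces the intertwiner of that factor times $\gamma(z)^{\delta_{ar}}$, where
$$\gamma(z)=\prod_{j=1}^m\frac{z-u_j-id_rs/2}{z-u_j+id_rs/2}.$$

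**(K4)** For a suitable common origin of the spectral parameters, $W_{a,m}(u)$ is unitary for real $u$, and $W_{a,m}(u)\otimes W_{a,m}(\bar u)$ is unitary for $|\mathrm{Im}\,u|<d_a/2$.

Fact (K1) is Chari's cyclicity criterion [18], combined with the symmetry that reverses the spectral parameter. Fact (K2) is the T-system [19]. Both are statements about $q$-characters, so they pass from quantum loop algebras to Yangians by [20]. Fact (K3) gives the familiar scalar in the T-system. It holds because the universal R-matrix acts on top vectors through its abelian part [21], and the highest weights of the two factors differ by $m$ simple loop roots placed at the $u_j$. Fact (K4) is proved in Appendix A.

If $W$ is irreducible and unitary, then $\check R_W(z)$ is unitary for real $z$. Indeed, for generic real $z$ it intertwines irreducible unitary modules and preserves the norm of the top vector. By (K1) we also have $\check R_V(0)=1$. Hence $h=i\check R_V'(0)$ is Hermitian. The chain and its pressure are
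$$H_L=\sum_{j\in\mathbb Z/L}h_{j,j+1},\qquad Z_L=\mathrm{Tr}\,e^{-\beta H_L+\mu},\qquad\mathcal P(\beta,\mu)=\lim_{L\to\infty}\frac1L\log Z_L.\tag{2.2}$$
Here $\beta\in\mathbb R$, and $\mu$ lies in the real Cartan subalgebra and acts on all sites. The free energy is $-\mathcal P/\beta$.

For the vector representation of $\mathfrak{sl}(n)$ one has $h=\mathbf P-1$, with $\mathbf P$ the permutation. Thus $\beta>0$ is the antiferromagnet. For a rectangle, $-h$ is the digamma density of [1], up to an additive constant.

The following kernels will appear:
$$\varphi_y(x)=\frac1{2\pi}\frac{y}{x^2+y^2/4},\qquad G^a_{ml}(x)=\sum_{j=1}^{\min(m,l)}\varphi_{d_a(m+l+1-2j)}(x)=\sum_{j=1}^m\varphi_{d_al}\big(x+\tfrac i2d_a(m+1-2j)\big).\tag{2.3}$$
The two expressions agree by partial fractions. The Fourier transform of $\varphi_y$ is $e^{-y|k|/2}$.

We also need the characters $\chi_{a,m}=\mathrm{Tr}_{W_{a,m}}e^\mu$. If $\mu$ is strictly dominant, then
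$$1\le e^{-m(\omega_a,\mu)}\chi_{a,m}\le\prod_{\alpha>0}\big(1-e^{-(\alpha,\mu)}\big)^{-\mathrm{ht}\,\alpha}.\tag{2.4}$$
To see this, pass to the associated graded $\mathfrak g[t]$-module. The weight $m\omega_a-\alpha_b$ has multiplicity $\delta_{ab}$, so $f_b\otimes t^j$ kills the top vector for $j\ge1$. Taking commutators, so does $f_\alpha\otimes t^j$ for $j\ge\mathrm{ht}\,\alpha$. The Poincaré–Birkhoff–Witt theorem gives (2.4).

### 2.2 Chains with an Impurity

Let $W$ be a tensor product of modules $W_{a,m}(u)$ with $2|\mathrm{Im}\,u|<d_a+d_r$. By (K1), $\check R_W$ is regular and invertible at $0$. Put
$$A=\check R_W(0),\qquad\kappa=iA^{-1}\check R_W'(0),\qquad h[W]=\kappa_{12}+A_{12}^{-1}h_{23}A_{12}.\tag{2.5}$$
The last operator acts on $V\otimes W\otimes V$, and subscripts indicate positions in the tensor product.

Insert $W$ between the sites $0$ and $1$, and replace $h_{0,1}$ by $h[W]$. Call the resulting Hamiltonian $H_L[W]$. Its partition function, with $\mu$ acting on $W$ as well, is $Z_L[W]$. For $W=V$ we have $A=1$ and $\kappa=h$, so
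$$Z_L[V]=Z_{L+1}.\tag{2.6}$$

To let $L\to\infty$ we use Araki's theorems [22] on translation invariant finite-range interactions in one dimension. Write $\Theta=-\beta H_L+\mu$.

- For a local operator $B$, the operators $B(t)=e^{-t\Theta}Be^{t\Theta}$ converge in norm to quasi-local operators, uniformly for $t\in[0,1]$.
- The equilibrium state $\langle\,\cdot\,\rangle$ of the infinite chain is unique, translation invariant and clustering. In particular it is the limit of the Gibbs states of the rings.

The exponent in $Z_L[W]$ is $\Theta+B$, with $B=\mu_W-\beta(h[W]-h_{0,1})$. The Dyson series
$$\mathcal E(B)=e^{-\Theta}e^{\Theta+B}=\sum_{j\ge0}\int_{1>t_1>\dots>t_j>0}B(t_1)\cdots B(t_j)\,d^jt$$
has a norm limit as $L\to\infty$, which is entire in $B$. Therefore the limit
$$T[W]=\lim_{L\to\infty}\frac{Z_L[W]}{Z_L}=\big\langle\mathrm{Tr}_W\,\mathcal E(B)\big\rangle\tag{2.7}$$
exists, whether or not $B$ is Hermitian.

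We define $T_{a,m}(u)=T[W_{a,m}(u)]$. This function is holomorphic on a neighborhood of the closed strip
$$\Sigma_a=\{|\mathrm{Im}\,u|\le d_a/2\}.$$
It tends to $\chi_{a,m}$ at both ends of the strip, because $B\to\mu_W$ there. By (2.6),
$$\mathcal P=\log T_{r,s}(0).\tag{2.8}$$

### 2.3 Fusion of Impurities

On $V(z)\otimes V\otimes W$ the Yang–Baxter equation reads
$$\check R_V(z)_{23}\,\check R_W(z)_{12}\,A_{23}=A_{12}\,\check R_W(z)_{23}\,\check R_V(z)_{12}.$$
Its derivative at $z=0$ is
$$A_{23}(h_{12}+\kappa_{23})A_{23}^{-1}=h[W].\tag{2.9}$$
For two impurities, (2.5) gives $h[W\otimes W']=\kappa+A^{-1}h[W']A$, where $A$ and $\kappa$ belong to $W$.

Conjugate $H_L[W\otimes W']$ by $A$. By (2.9) the result is the Hamiltonian with $h[W]$ on the bond $(-1,0)$ and $h[W']$ on the bond $(0,1)$. Each further conjugation moves $W$ one more bond to the left. None of this changes the partition function, since $A$ commutes with $\mathfrak g$.

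Let $B_{-j}$ be the translate of the perturbation for $W$ by $j$ bonds, and $B'$ the perturbation for $W'$. We have shown that for every $j\geq 1$
$$T[W\otimes W']=\big\langle\mathrm{Tr}_{W\otimes W'}\,\mathcal E(B_{-j}+B')\big\rangle.$$
As $j\to\infty$, the commutators $[B_{-j}(t),B'(t')]$ tend to zero in norm. Hence $\mathcal E(B_{-j}+B')-\mathcal E(B_{-j})\mathcal E(B')\to0$, and clustering gives
$$T[W\otimes W']=T[W]\,T[W'].\tag{2.10}$$

Now take for $W$ the module in (K2), with real $u=x$. The R-matrix respects submodules, so $H_L[W]$ is block triangular. By (K3) its diagonal blocks are the Hamiltonians of the two composition factors, the second shifted by
$$i\delta_{ar}\,\gamma'(0)/\gamma(0)=-2\pi\delta_{ar}G^r_{ms}(x).$$
Taking traces and using (2.10), we obtain
$$T_{a,m}(x+\tfrac i2d_a)\,T_{a,m}(x-\tfrac i2d_a)=T_{a,m+1}(x)\,T_{a,m-1}(x)+q_{a,m}(x)\,T[M_{a,m}(x)],\tag{2.11}$$
where
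$$q_{a,m}=\exp\big(2\pi\beta\,\delta_{ar}G^r_{ms}\big).$$
Here $T[M_{a,m}(x)]$ is the product of the T-functions of the factors of $M_{a,m}(x)$.

### 2.4 Analytic Properties of T-functions

Suppose that $W$ is irreducible and unitary. Then $A$ is unitary and $\kappa$ is Hermitian. So $H_L[W]$ differs from $H_L$ by a Hermitian operator of norm at most $\|\kappa\|+2\|h\|$. By the min-max principle $T[W]$ is positive, and
$$\big|\log T[W]-\log\mathrm{Tr}_We^\mu\big|\le|\beta|\,\big(\|\kappa\|+2\|h\|\big).\tag{2.12}$$

We apply this to both modules in (K4), which are irreducible by (K1). The first shows that $T_{a,m}$ is positive on the real axis, so $T_{a,m}(\bar u)=\overline{T_{a,m}(u)}$. The second, together with (2.10), gives
$$|T_{a,m}(u)|^2=T[W_{a,m}(u)\otimes W_{a,m}(\bar u)]>0\qquad\text{for }|\mathrm{Im}\,u|<d_a/2.$$
The non-real centers in $M_{a,m}(x)$ come in conjugate pairs. Hence the right side of (2.11) is positive, which excludes zeros on the edges. *Thus $T_{a,m}$ has no zeros on $\Sigma_a$.*

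We need some notation. A *harmonic family* $f$ consists of bounded continuous real functions $f_{a,m}$ on $\Sigma_a$, harmonic inside, with $f_{a,m}(\bar u)=f_{a,m}(u)$ and $f_{a,0}=0$. For real $x$ put
$$(Df)_{a,m}=2f_{a,m}(x+\tfrac i2d_a),\qquad(Sf)_{a,m}=f_{a,m+1}(x)+f_{a,m-1}(x),\qquad(Nf)_{a,m}=\sum f_{b,l}(u').$$
The last sum runs over the factors $W_{b,l}(u')$ of $M_{a,m}(x)$. Then $t_{a,m}=\log|T_{a,m}|$ is a harmonic family, and (2.11) becomes
$$e^{Dt}=e^{St}+q\,e^{Nt}.\tag{2.13}$$
By (K2), the constant family $\log\chi$ solves this equation with $q=1$. That relation is the Q-system.

It remains to control large $m$. The module $W_{a,m}(x)$ is the top subquotient of a product of $m$ fundamental modules. So its R-matrix has a least common denominator of degree at most $Cm$. By (K1) the poles are at distance at least $m/C$ from the real axis, on which the R-matrix is unitary.

Multiply the R-matrix by the Blaschke product of its poles in one half-plane, and apply the maximum principle. Doing this in both half-planes bounds its norm by $(1+C/m)^{Cm}$ in a fixed strip. By Cauchy's estimate, $\|\kappa\|$ is bounded uniformly in $m$ and $x$. Now (2.12) gives
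$$|t_{a,m}-\log\chi_{a,m}|\le C|\beta|\tag{2.14}$$
on the real axis, with $C$ independent of $m$, $\beta$ and $\mu$.

The same bound holds on all of $\Sigma_a$. For $f=t-\log\chi$, the Q-system shows that $e^{Df}$ is a convex combination of $e^{Sf}$ and $qe^{Nf}$. At long nodes these involve only values on the real axis. This bounds $f$ on the edges, and hence inside. The same argument then applies at short nodes.

### 2.5 A Maximum Principle

**Lemma.** *Let $p_{a,m}(x)\ge0$ and $q_{a,m}(x)>0$ be arbitrary. Let $f$ and $g$ be harmonic families with*
$$e^{Df}\le p\,e^{Sf}+q\,e^{Nf},\qquad e^{Dg}\ge p\,e^{Sg}+q\,e^{Ng}.$$
*If $f-g$ is bounded above uniformly in $a$ and $m$, then $f\le g$.*

*Proof.* Let $\delta_{a,m}=\sup(f_{a,m}-g_{a,m})$, viewed as a constant family. This supremum equals the supremum over the upper edge of the strip. Dividing the two inequalities therefore gives
$$2\delta_{a,m}\le\max\big((S\delta)_{a,m},(N\delta)_{a,m}\big).\tag{2.15}$$
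Suppose that some $\delta_{a,m}$ is positive. Then $\delta_{a,m}/(m\omega_a,\rho)$ has a positive maximum $\sigma$, attained at finitely many indices. Choose one with $m$ largest. There $S\delta<2\delta_{a,m}$, and also
$$(N\delta)_{a,m}\le\sigma\,(2m\omega_a-m\alpha_a,\rho)<2\delta_{a,m}.$$
This contradicts (2.15). $\square$

Applying the lemma in both directions, we arrive at our first result.

**Theorem 1.** *Let $\mathfrak g$ be any simple Lie algebra, $V=W_{r,s}(0)$ any KR module, and $\beta,\mu$ real. Equation (2.13) has exactly one solution in harmonic families for which $t-\log\chi$ is uniformly bounded. The pressure of the chain is $\mathcal P=t_{r,s}(0)$.*

For simply-laced $\mathfrak g$, the Poisson formula turns (2.13) into closed equations on the real line:
$$t_{a,m}=\frac1{2\cosh\pi x}*\log\Big(e^{t_{a,m+1}+t_{a,m-1}}+q_{a,m}\prod_{b\sim a}e^{t_{b,m}}\Big).$$

### 2.6 Thermodynamic Bethe Equations

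Let $\mu$ be strictly dominant. This loses no information, since $\mathcal P$ is continuous and Weyl invariant. Define
$$\eta=q^{-1}e^{(S-N)t},\qquad X=\log(1+\eta),\qquad\bar X=\log(1+\eta^{-1}).$$
Then (2.13) says
$$(D-S)t=\bar X,\qquad(D-N)t=X+\log q.\tag{2.16}$$
By (2.4) and (2.14), $\bar X_{a,m}\le\eta_{a,m}^{-1}\le Ce^{-m(\alpha_a,\mu)}$.

For continuous functions $g_{a,l}$ on $\mathbb R$ whose suprema decay exponentially in $l$, put
$$(\mathcal Gg)_{a,m}(u)=\sum_l\int\mathrm{Re}\,G^a_{ml}(u-y)\,g_{a,l}(y)\,dy.$$
Since $2\,\mathrm{Re}\,\varphi_y(x+iy')=\varphi_{y+2y'}(x)+\varphi_{y-2y'}(x)$, this is a uniformly bounded harmonic family. The same identity gives
$$2\,\mathrm{Re}\,G^a_{ml}(x+\tfrac i2d_a-i0)=G^a_{m+1,l}(x)+G^a_{m-1,l}(x)+\delta_{ml}\,\delta(x).\tag{2.17}$$
It follows that
$$(D-S)\mathcal Gg=g,\qquad(D-N)\mathcal Gg=g+K*g,\tag{2.18}$$
where the nonzero entries of the matrix $K$ are
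$$K_{am,al}=G^a_{m+1,l}+G^a_{m-1,l},\qquad K_{am,bl}=K_{bl,am}=-G^b_{md_a/d_b,\;l}\quad(b\sim a,\ d_b\le d_a).\tag{2.19}$$
For the row of a short node with a long neighbor, one adds up the interlaced strings using the last expression in (2.3). The entries of $K$ are even, and $K$ is symmetric by (2.17). These are the usual scattering kernels of strings.

The constant family $\hat\mu_{a,m}=m(\omega_a,\mu)$ satisfies $(D-S)\hat\mu=0$ and $(D-N)\hat\mu=m(\alpha_a,\mu)$. So $f=t-\hat\mu-\mathcal G\bar X$ is uniformly bounded and satisfies $Df=Sf$. The sequence $\sup|f_{a,m}|$ is then convex in $m$, bounded, and zero at $m=0$. Hence it vanishes, and
$$t=\hat\mu+\mathcal G\bar X.\tag{2.20}$$
Inserting this into (2.16) and (2.8) gives the two formulas below.

**Theorem 2.** *For every $\mathfrak g$, $V$, real $\beta$ and strictly dominant $\mu$, the equations*
$$\log\eta_{a,m}=m(\alpha_a,\mu)-2\pi\beta\,\delta_{ar}G^r_{ms}+\sum_{b,l}K_{am,bl}*\log(1+\eta_{b,l}^{-1})\tag{2.21}$$
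*have exactly one positive continuous solution for which $\sup\eta_{a,m}^{-1}$ decays exponentially in $m$. The pressure is*
$$\mathcal P=s(\omega_r,\mu)+\sum_{m\ge1}\int G^r_{sm}(x)\log\big(1+\eta_{r,m}(x)^{-1}\big)\,dx.\tag{2.22}$$

For uniqueness, note that any such solution defines a harmonic family by (2.20). By (2.18) this family satisfies (2.16), hence (2.13), and Theorem 1 applies.

## 3 Low Temperatures

### 3.1 Ground State in a Field

We now let $\beta\to+\infty$, using the following compactness argument. A sequence of harmonic families, bounded for each $(a,m)$, has a subsequence converging locally uniformly inside the strips. The operators $S$ and $N$ involve only interior values. So an equation of the type (2.13) forces the edge values to converge as well, and the limit is again a harmonic family.

Take $\mu=\beta\nu$ with $\nu$ strictly dominant. By (2.4) and (2.14), $\beta^{-1}t-\hat\nu$ is uniformly bounded for $\beta\ge1$. Every limit $f$ of $\beta^{-1}t$ satisfies
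$$Df=\max\big(Sf,\ Nf+2\pi\delta_{ar}G^r_{ms}\big).\tag{3.1}$$
Two solutions of (3.1) again obey (2.15). So the solution with $f-\hat\nu$ uniformly bounded is unique, and $\beta^{-1}t$ converges to it. Hence $\varepsilon=\lim\beta^{-1}\log\eta$ exists.

The bound $\beta^{-1}\bar X_{a,m}\le\log(1+e^{C-m(\alpha_a,\nu)})$ allows us to pass to the limit in (2.21) and (2.22). Moreover, $-\mathcal P/\beta$ is within $\beta^{-1}\log\dim V$ of the ground state energy per site. With $\varepsilon^-=\max(-\varepsilon,0)$ we obtain the following.

**Theorem 3.** *The equations*
$$\varepsilon_{a,m}=m(\alpha_a,\nu)-2\pi\delta_{ar}G^r_{ms}+\sum_{b,l}K_{am,bl}*\varepsilon^-_{b,l}$$
*have exactly one solution in bounded continuous functions that are nonnegative for large $m$. The ground state energy per site of $H_L-\nu$ tends to*
$$-s(\omega_r,\nu)-\sum_m\int G^r_{sm}\,\varepsilon^-_{r,m}\,dx.$$

Uniqueness holds because $\hat\nu+\mathcal G\varepsilon^-$ solves (3.1) for any such solution.

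### 3.2 Subtracting the Ground State

From now on $\mu$ is fixed, and the *level* $\ell=d_rs$ is assumed to be an integer. This is automatic for simply-laced $\mathfrak g$. Put $s_a=\ell/d_a$.

The deformed Cartan matrix has the nonzero entries
$$\mathsf C_{aa}(k)=2\cosh\frac{d_ak}2,\qquad\mathsf C_{ab}(k)=-\frac{\sinh(\max(d_a,d_b)k/2)}{\sinh(d_bk/2)}\quad(a\sim b).$$
Define
$$E_a(x)=\int e^{ikx}\,\mathsf C(k)^{-1}_{ar}\,dk,\qquad e_0=-\int G^r_{ss}(x)E_r(x)\,dx.\tag{3.2}$$
In Appendix B we show that $E_a$ is even, smooth and positive, and that for some $c_a>0$
$$E_a(x)\sim c_ae^{-vx},\qquad E_a'(x)\sim-vc_ae^{-vx}\qquad(x\to+\infty),\tag{3.3}$$
where $v=2\pi/h^\vee$.

The Fourier transform of $G^a_{ml}$ is
$$\hat G^a_{ml}(k)=e^{-d_a|k|\max(m,l)/2}\,\frac{\sinh(d_ak\min(m,l)/2)}{\sinh(d_ak/2)}.$$
With (2.17) and (2.19), this shows that the $(am,bs_b)$ entry of $1+\hat K$ equals $\hat G^a_{ms_a}\mathsf C_{ab}$. Let $E$ be the family $E_{a,m}=\delta_{ms_a}E_a$. Then
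$$(E+K*E)_{a,m}=2\pi\delta_{ar}G^r_{ms}.\tag{3.4}$$
By (2.18), the harmonic family $\theta=t-\beta\,\mathcal GE$ therefore satisfies
$$e^{D\theta}=e^{-\beta E}e^{S\theta}+e^{N\theta},\qquad\theta_{r,s}(0)=\mathcal P+\beta e_0.\tag{3.5}$$
The temperature now enters only through a coefficient between $0$ and $1$.

### 3.3 Screening of Impurities

The Q-system shows that $\chi_{a,m}/\chi_{a,m-1}$ decreases in $m$. Since all $\chi_{a,m}\ge1$, these ratios lie between $1$ and $\chi_{a,1}$. Define
$$\underline\theta_{a,m}=0\quad(m\le s_a),\qquad\underline\theta_{a,m}=\log\chi_{a,m-s_a}\quad(m\ge s_a).$$
This family differs from $\log\chi$ by a uniformly bounded amount.

Adding $s_a$ to $m$ adds $s_b$ to the length of every string at node $b$ in $M_{a,m}$. Hence $\underline\theta$ solves (3.5) for $m>s_a$. For $m\le s_a$ it satisfies the first inequality of the lemma, since there $D\underline\theta=N\underline\theta=0$. The family $\log\chi$ satisfies the second inequality. So for all $\beta>0$
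$$\underline\theta\le\theta\le\log\chi.\tag{3.6}$$

As $\beta\to\infty$, every limit of $\theta$ solves (3.5) with the coefficient $e^{-\beta E_a}$ replaced by $0$. By the lemma this equation has only one solution within the bounds (3.6). That solution is invariant under real translations, and is therefore a constant family $\log Q_{a,m}$.

At $m=s_a$ the equations read $\sum_b\mathsf C_{ba}(0)\log Q_{b,s_b}=0$, so $Q_{a,s_a}=1$. The system then splits in two. For $m>s_a$, uniqueness identifies $\log Q$ with $\underline\theta$. For $m<s_a$ we find the unique positive solution of the *restricted* Q-system, that is, the Q-system with boundary values $Q_{a,0}=Q_{a,s_a}=1$. We have proved:

**Theorem 4.** *As $\beta\to\infty$, locally uniformly for real $x$,*
$$\log T_{a,m}(x)=\beta\,(G^a_{ms_a}*E_a)(x)+\log Q_{a,m}+o(1).$$
*For $m\le s_a$, the $Q_{a,m}$ form the positive solution of the restricted Q-system. For $m\ge s_a$, $Q_{a,m}=\chi_{a,m-s_a}$. In particular, the ground state energy per site of $H_L$ tends to $e_0$.*

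At $\mu=0$, the number $\log Q_{a,m}$ is the residual entropy of the impurity [23]. The cases $m<s_a$, $m=s_a$ and $m>s_a$ are those of overscreening, exact screening and underscreening.

### 3.4 Central Charge from Functional Relations

Let $\mu$ be strictly dominant. Put
$$\lambda=(D-S)\theta=\bar X-\beta E,\qquad w=e^{-X}=e^{(N-D)\theta},\qquad X_a=X_{a,s_a}.$$
These functions are smooth. They are also even, by the uniqueness in Theorem 1.

By (2.4) and (3.6), $\theta-\hat\mu$ is bounded uniformly in $\beta>0$. Since $\eta=e^{-\beta E+(S-N)\theta}$, we obtain
$$|\lambda_{a,m}|+w_{a,m}\le Ce^{-m(\alpha_a,\mu)},\qquad0<X_a\le Ce^{-\beta E_a},\tag{3.7}$$
with $C$ independent of $\beta$ and $x$. Equations (2.20) and (2.18) give
$$\theta=\hat\mu+\mathcal G\lambda,\qquad X_{a,m}=m(\alpha_a,\mu)+(\lambda+K*\lambda)_{a,m}.\tag{3.8}$$

Integrate the second equation against $E$. The definition of $E_a$ gives $\sum_as_a\alpha_a\int E_a=2\pi s\,\omega_r$. Using the symmetry of $K$ and (3.4), we find
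$$\sum_a\int E_aX_a\,dx=2\pi\Big(s(\omega_r,\mu)+\sum_m\int G^r_{sm}\lambda_{r,m}\,dx\Big)=2\pi(\mathcal P+\beta e_0).\tag{3.9}$$

We evaluate the left side with the Rogers dilogarithm
$$\Lambda(w)=-\frac12\int_0^w\Big(\frac{\log(1-y)}y+\frac{\log y}{1-y}\Big)dy,\qquad\Lambda(1)=\frac{\pi^2}6.$$
For each index $(a,m)$ we have $2\Lambda(w)'=X\bar X'-\bar XX'$, where primes denote $d/dx$. Substituting $\bar X=\lambda+\beta E$ and (3.8) gives
$$2\Lambda(w)'=\beta(XE'-EX')+m(\alpha_a,\mu)\lambda'+\big(\lambda\,(K*\lambda)\big)'-2\lambda\,(K'*\lambda).\tag{3.10}$$

The sum of the last terms is also a derivative. Writing $I,J$ for pairs $(a,m)$, let
$$\Psi(x)=\sum_{I,J}\iint_{y<x<z}K'_{IJ}(z-y)\,\lambda_I(z)\,\lambda_J(y)\,dy\,dz.$$
The integrals $\int|K_{IJ}|$ and $\int(1+|x|)|K'_{IJ}|$ grow at most linearly with the indices. By (3.7), all sums and integrals here are therefore dominated uniformly in $\beta$. Since $K$ is symmetric and even, $\Psi'=-\sum_I\lambda_I(K'*\lambda)_I$.

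Now set
$$\Phi=\sum_{a,m}\Big(2\Lambda(w_{a,m})-m(\alpha_a,\mu)\lambda_{a,m}\Big)-\Big[\sum_I\lambda_I(K*\lambda)_I+2\Psi\Big].$$
Integrate (3.10) over $[0,x]$, sum over the indices, and let $x\to\infty$. After one integration by parts,
$$\Phi(\infty)-\Phi(0)=\beta\sum_a\Big(E_a(0)X_a(0)+2\int_0^\infty X_aE_a'\,dx\Big).\tag{3.11}$$

Consider the right side as $\beta\to\infty$. By (3.7), $\beta X_a\to0$ on compact sets. By (3.7) and (3.3), $\beta\int E_aX_a$ stays bounded. So we may replace $E_a'$ by $-vE_a$, with an error $o(1)$. By (3.9) the right side is
$$-2\pi v\beta\,(\mathcal P+\beta e_0)+o(1).\tag{3.12}$$

On the left side, $\theta$ tends to $\log\chi$ as $x\to\infty$, and to $\log Q$ on compact sets as $\beta\to\infty$. By dominated convergence we may evaluate $\Phi$ on these two constant families. On constants the square bracket vanishes, because $2\int_0^\infty xK'\,dx=-\int_{\mathbb R}K\,dx$. Two contributions remain.

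The first comes from the dilogarithms. The terms of $Q$ with $m>s_a$ cancel those of $\chi$, and each term with $m=s_a$ has $w=1$. For the remaining terms we use the dilogarithm identity for the positive solution of the restricted Q-system, proved for all $\mathfrak g$ in [24]:
$$\frac6{\pi^2}\sum_a\sum_{m=1}^{s_a-1}\Lambda\Big(1-\frac{Q_{a,m+1}Q_{a,m-1}}{Q_{a,m}^2}\Big)=\frac{\ell\dim\mathfrak g}{\ell+h^\vee}-\mathrm{rank}\,\mathfrak g.$$
The dilogarithms thus contribute $-\pi^2c/3$ to (3.11), with $c$ as in (1.1).

The second comes from the terms linear in $\lambda$. With $\delta_m=\log(\chi_{a,m}/Q_{a,m})$, summation by parts gives
$$\sum_{m=1}^{j}m\,(2\delta_m-\delta_{m+1}-\delta_{m-1})=\delta_j+j\,(\delta_j-\delta_{j+1}).$$
By the Q-system and (2.4), the second differences of $\log\chi_{a,m}$ decay exponentially. The first differences therefore tend exponentially fast to $(\omega_a,\mu)$, and the sum tends to $s_a(\omega_a,\mu)$. These terms contribute
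$$-\sum_as_a(\alpha_a,\mu)(\omega_a,\mu)=-\ell\,(\mu,\mu).$$

Comparison with (3.12) gives the limit of $\beta(\mathcal P+\beta e_0)$ for strictly dominant $\mu$. These functions of $\mu$ are Weyl invariant and convex. Their convergence on a dense set implies locally uniform convergence everywhere. We have reached our last result.

**Theorem 5.** *Let $\mathfrak g$ be any simple Lie algebra, and let $\ell=d_rs$ be an integer. As $\beta\to+\infty$, locally uniformly in $\mu$,*
$$\mathcal P(\beta,\mu)=-\beta e_0+\frac1{v\beta}\Big(\frac{\pi c}6+\frac{\ell\,(\mu,\mu)}{2\pi}\Big)+o(\beta^{-1}),\qquad c=\frac{\ell\dim\mathfrak g}{\ell+h^\vee},\quad v=\frac{2\pi}{h^\vee}.$$

At $\mu=0$ this is (1.1). The term quadratic in $\mu$ is the magnetic response of a current algebra of level $\ell$.

### 3.5 The $\mathfrak{gl}(n)$ Chains

For the rectangle with $r$ rows and $s$ columns we have
$$c=\frac{s(n^2-1)}{s+n},\qquad v=\frac{2\pi}n,\qquad\mathsf C(k)^{-1}_{rr}=\frac{\sinh(rk/2)\,\sinh((n-r)k/2)}{\sinh(k/2)\,\sinh(nk/2)}.$$
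Expanding $e_0=-\int\hat G^r_{ss}\,\mathsf C^{-1}_{rr}\,dk$ in exponentials gives a sum of digamma functions over the boxes of the diagram:
$$e_0=-\frac2n\sum_{i=1}^r\sum_{j=1}^s\Big[\psi\Big(\frac{n-r+i+j-1}n\Big)-\psi\Big(\frac{i+j-1}n\Big)\Big].$$
For $n=2$ this is $-2\log2$ at spin $\frac12$ and $-2$ at spin $1$, in agreement with [4].

The restricted Q-system is solved by the characters at $e^{2\pi i\rho/(n+s)}$, namely
$$Q_{a,m}=\prod_{i=1}^a\prod_{j=1}^{n-a}\frac{\sin\frac{\pi(m+i+j-1)}{n+s}}{\sin\frac{\pi(i+j-1)}{n+s}},\qquad0\le m\le s.$$
These numbers are positive and equal $1$ at $m=s$, so they are the ones in Theorem 4. For example, the integrable spin-$1$ chain has $c=\frac32$, and a spin-$\frac12$ impurity in it has residual entropy $\log\sqrt2$.

## A Unitarity of Kirillov–Reshetikhin Modules

We prove (K4) from (K1) and (K2). The method is the classical construction of complementary series and their endpoints. Related polarizations for quantum affine algebras appear in [25].

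For $x\in\mathfrak k$ put $x^*=-x$ and $J(x)^*=-J(x)$. Drinfeld's relations equate Lie polynomials in the generators with $\hbar^2$ times symmetrized cubic expressions. As $\hbar^2$ is real, $*$ extends to an antilinear anti-involution. As $\hbar$ is imaginary, $*$ commutes with the coproduct (2.1).

The antidual $W^\dagger$ of a module is thus a module with the same $\mathfrak g$-character, and
$$(W\otimes W')^\dagger=W^\dagger\otimes W'^\dagger,\qquad W(u)^\dagger=W^\dagger(\bar u).$$
An irreducible module with $W\cong W^\dagger$ has an invariant Hermitian form, unique up to a real factor.

*Complementary series.* Suppose that $W=W_{a,m}(0)$ is unitary. Let $\check R(z)$ be the normalized intertwiner $W(z)\otimes W\to W\otimes W(z)$. By (K1) it is regular and invertible for $|\mathrm{Im}\,z|<d_a$. It satisfies $\check R(0)=1$ and $\check R(z)\check R(-z)=1$, and it is unitary for real $z$. Hence $\check R(z)^\dagger=\check R(-\bar z)$.

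So $\check R(2iy)$ is Hermitian and invertible for $|y|<d_a/2$, and by continuity it is positive. For $u=x+iy$, the form $\langle\,\cdot\,,\check R(2iy)\,\cdot\,\rangle$ is an invariant inner product on $W(u)\otimes W(\bar u)$. Thus the second half of (K4) follows from the first.

*The endpoint.* Take $x=0$ and write these representations $\pi_y$ in orthonormal bases. For each generator $\xi$, the squared Hilbert–Schmidt norm of $\pi_y(\xi)$ is $\mathrm{Tr}\,\pi_y(\xi^*\xi)$, a polynomial in $y$. So a subsequence converges as $y\to d_a/2$.

The limit is a unitary representation with the same traces as the module in (K2). It therefore has the same composition factors. Hence $W_{a,m+1}(0)\otimes W_{a,m-1}(0)$ and $M_{a,m}(0)$ are unitary.

*Separating factors.* Suppose that an irreducible tensor product is unitary, and that each factor is isomorphic to its antidual. The product of their Hermitian forms is then definite, so each factor is unitary.

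The second hypothesis is checked by comparing Drinfeld polynomials, which multiply under tensor products. If it holds for $W_{a,m-1}(0)$ and for $W_{a,m+1}(0)\otimes W_{a,m-1}(0)$, it holds for $W_{a,m+1}(0)$. By induction, unitarity of $W_{a,1}(0)$ gives unitarity of all $W_{a,m}(0)$.

Next, $M_{a,1}(0)$ is the product of the $W_{b,1}(0)$ for $b\sim a$ with $d_b\ge d_a$, and possibly one KR module at a shorter node. The antidual of a fundamental module is fundamental at the same node. So, if shorter nodes have already been treated, the same comparison shows that these $W_{b,1}(0)$ are unitary. Starting from a node of minimal $d_a$, we reach first all short nodes and then all long ones.

*The starting point.* Except in type $E_8$, some fundamental $\mathfrak g$-module at such a node extends to the Yangian with $J(x)=0$ [17]. One may take the vector representation in types $A$, $C$ and $D$, and the spinor in type $B$. For $E_6$, $E_7$, $F_4$ and $G_2$, take the representations of dimension $27$, $56$, $26$ and $7$. These modules are clearly unitary.

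For $E_8$, Drinfeld's fundamental module $\mathfrak g\oplus\mathbb Ce$ [17] has $J(x)y=(x,y)e$ and $J(x)e=-30\hbar^2x=30x$. It is unitary for the inner product that equals $-(\,\cdot\,,\cdot\,)$ on $\mathfrak k$ and has $\langle e,e\rangle=30$.

In each case we choose the origin of the spectral parameter so that this module is $W_{a,1}(0)$. This does not affect (K1)–(K3), which involve only differences.

## B Inverse of the Deformed Cartan Matrix

Write $\mathsf C=\mathsf D(1-\Gamma)$, with $\mathsf D$ the diagonal part. The nonzero entries of $\mathsf D^{-1}$ and $\Gamma$ are positive combinations of functions $\cosh(yk)/\cosh(d_ak/2)$ with $|y|<d_a/2$. These decay exponentially, and are Fourier transforms of positive even functions.

The spectral radius of $\Gamma(0)$ is less than $1$, because the Cartan matrix is of finite type. So the Neumann series for $\mathsf C^{-1}$ converges. Since the Dynkin diagram is connected, $E_a$ is positive. It is also even and smooth.

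With $m_j$ the exponents of $\mathfrak g$, the determinant is
$$\det\mathsf C(k)=\begin{cases}\prod_j\big(2\cosh\frac k2-2\cos\frac{\pi m_j}{h^\vee}\big)&A,\ D,\ E,\\[2pt]2\cosh\frac{h^\vee k}4&B,\ C,\\[2pt]2\cosh\frac{3k}2-1&F_4,\\[2pt]2\cosh\frac{2k}3-1&G_2.\end{cases}$$
In every case its only zeros with $|\mathrm{Im}\,k|\le v$ are the simple zeros $k=\pm iv$.

For $0\le y\le v$, the real matrix $\mathsf C(iy)$ is irreducible with nonpositive off-diagonal entries. Its lowest eigenvalue is positive at $y=0$ and first vanishes at $y=v$. By the Perron–Frobenius theorem, the left and right null vectors of $\mathsf C(iv)$ are positive. Hence every entry of $\mathsf C^{-1}$ has a nonzero residue at $iv$. Shifting the contour in (3.2) past this pole gives (3.3).
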